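\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{alg}[theo]{Algorithm}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\girth}{\mathrm{girth}}

\title{Cofinal expanders and finite simple groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that the finite simple groups of large rank can be
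made into expanders whose Cayley graphs converge locally to that of any
given non-elementary cubulated hyperbolic group with no non-trivial finite
normal subgroup. In particular they are cubic expanders with girth tending
to infinity. They are also the deck groups of covers of any closed
hyperbolic surface or $3$-manifold, with a uniform spectral gap and
injectivity radius tending to infinity. The proof combines cutting and
regluing of covers with the theory of special cube complexes and with the
expanders of Kassabov, Lubotzky and Nikolov.
\end{abstract}

\maketitle

\section{Introduction}\label{sect.intro}

A \emph{cofinal expander family} for a finitely generated group $\Ga$ is a
sequence of finite quotients whose Cayley graphs are expanders and agree
with the Cayley graph of $\Ga$ on larger and larger balls. If $\Ga$ is the
fundamental group of a closed hyperbolic manifold, this amounts to a
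sequence of regular covers whose first eigenvalue $\la_1$ is bounded away
from zero, while the injectivity radius tends to infinity (see \cite{Br}).

The classical examples are congruence quotients of arithmetic groups.
Bourgain and Gamburd \cite{BG} extended them to thin subgroups of
$\mathrm{SL}(2,\ZZ)$. Long, Lubotzky and Reid \cite{LLR}, who were
interested in the growth of the Heegaard genus, then found cofinal expander
families for hyperbolic $3$-manifold groups. The simple groups involved in
each of these families have bounded rank.

We measure the two properties as follows. Here $S$ is a fixed finite
symmetric generating set of $\Ga$, and $|\ga|$ is the word length.

\begin{defin}
Let $\rho\colon\Ga\to G$ be an epimorphism onto a finite group.
\begin{enumerate}
\item[(i)] Its \emph{Kazhdan constant} $\kappa(\rho)$ is the infimum of
$\max_{s\in S}\|\rho(s)v-v\|$ over all unit vectors $v$ in unitary
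representations of $G$ without non-zero invariant vectors.
\item[(ii)] Its \emph{girth} is the least length of a non-trivial element
of $\ker\rho$.
\end{enumerate}
\end{defin}

By the \emph{rank} of a finite simple group we mean $n$ for $A_n$, and the
Lie rank for a group of Lie type. In unbounded rank, surjectivity, girth
and expansion have each been studied at length. Higman conjectured that a
non-elementary Fuchsian group maps onto almost all alternating groups.
After work of Conder \cite{Co}, this was proved by Everitt \cite{Ev} and
again by Liebeck and Shalev \cite{LS}; see \cite{LTW} for linear Hurwitz
groups of large rank. Alternating quotients of free groups with large girth
can be obtained from coverings of graphs \cite{Wi} or at random \cite{GH}.
Kassabov \cite{Ka} and Kassabov, Lubotzky and Nikolov \cite{KLN} found
expanding generating sets of bounded size for the simple groups of large
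rank. Recently Reiner \cite{Re} reduced the size to two for $A_n$ and
$S_n$, solving \cite[Problem 3.1(b)]{BL}.

However, expansion and girth are hard to combine. These proofs of expansion
exploit short relations: either those of a specially constructed group with
property (T), as also in \cite{EJK,CK}, or those between short words with
disjoint supports. A cofinal family must eventually violate every relation
that does not hold in $\Ga$. Therefore one is led to ask whether the simple
groups of large rank form a cofinal expander family for a free group, a
surface group or a hyperbolic $3$-manifold group. As far as we know, this
was open even for free groups and alternating quotients.

Our main result answers this question for all cubulated hyperbolic groups.

\begin{theo}\label{thm.main}
Let $\Ga$ be a non-elementary hyperbolic group which acts properly and
cocompactly on a CAT(0) cube complex and has no non-trivial finite normal
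subgroup. There exist $\eps>0$ and $r_0$ such that every finite simple group
$G$ of rank $r\geq r_0$ admits an epimorphism $\rho\colon\Ga\to G$ with
torsion-free kernel and
\[
\kappa(\rho)\geq\eps,\qquad \girth(\rho)\geq\eps\log\log r .
\]
\end{theo}

The point is that the Kazhdan constant does not deteriorate as the girth
grows. The constants are also independent of the field of definition of
$G$. The last hypothesis on $\Ga$ is necessary, since a finite normal
subgroup dies in every large simple quotient.

\begin{cor}\label{cor.geom}
Let $O$ be a closed hyperbolic orbifold of dimension $2$ or $3$. There is
$\eps>0$ such that every finite simple group of large rank $r$ is the deck
group of a regular manifold cover of $O$ with $\la_1\geq\eps$ and
injectivity radius at least $\eps\log\log r$.
\end{cor}

For the orbifold of type $(2,3,7)$ these covers are Hurwitz surfaces. The
next Corollary is the counterpart for graphs.

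\begin{cor}\label{cor.cubic}
There is $\eps>0$ such that every finite simple group of large rank $r$ is
generated by three involutions for which the Cayley graph is an
$\eps$-expander of girth at least $\eps\log\log r$.
\end{cor}

The Theorem and its Corollaries are proved in Section~\ref{sect.epi}. We
first build a large representation in which finitely many fixed words act
as the generators of \cite{KLN} on one summand. We then attach to it a
small cover in which all short relations fail. Two facts keep the Kazhdan
constant uniform. The small cover can be chosen with all its points at
bounded distance from the places of attachment
(Proposition~\ref{prop.chain}), and the errors which it causes in the fixed
words are harmless because they lie in a small group
(Lemma~\ref{lem.error}).

Our bound on the girth is probably far from optimal. We propose the
following Conjecture, which we do not prove (see Section~\ref{sect.conj}).

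\begin{conj}\label{conj.girth}
Theorem~\ref{thm.main} holds with $r^{\eps}$ in place of $\eps\log\log r$.
\end{conj}

The paper has two further sections. Section~\ref{sect.geom} sets up the
geometric language of handles and regluing, and Section~\ref{sect.proofs}
contains the proofs.

\begin{rem}
Several of our tools are adapted from earlier work. Handles generalize
those of the coset diagrams of Higman, Conder and Everitt \cite{Co,Ev},
which were linearized in \cite{LTW}. Storing several elements in one
generator and recovering them by commutators goes back to Hall \cite{Hal}.
Reiner \cite{Re} combined this device with bounded generation by
overlapping alternating groups to obtain expanders. The chains of
Proposition~\ref{prop.chain} resemble the actions of graph products in
\cite{Sa}.
\end{rem}

\section{Geometrical Background on Handles}\label{sect.geom}

From now on $\Ga$ is as in Theorem~\ref{thm.main} and $\CC$ is the cube
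complex. A quantity is \emph{bounded} if it has a bound depending only on
$\Ga$, $S$ and auxiliary choices which do not involve the simple group $G$.
Distances in $\CC$ are measured in the $1$-skeleton, and distances to a
hyperplane are measured to its carrier.

By Agol's Theorem \cite{Ag}, $\Ga$ has a torsion-free normal subgroup $N_0$
of finite index such that $N_0\backslash\CC$ is special \cite{HW}, with
embedded two-sided hyperplanes. We may assume that $N_0$ lies in the
intersection $\Ga_2$ of all subgroups of index at most $2$. Every
non-trivial element of $N_0$ translates a combinatorial geodesic
\cite{Hag}, which we call an \emph{axis}.

To avoid orbifolds, embed $\Ga/N_0$ in some $\SU(m)$ and put
\[
X=\Ga\backslash(\CC\times\SU(m)).
\]
The action is free, so $\pi_1X=\Ga$. We write $X_N$ for the cover given by
a subgroup $N$. The \emph{image} of a hyperplane $\hh$ in $X_N$ means the
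image of $\hh\times\SU(m)$. Paths are taken to lie over edge paths of
$\CC$, and their length is the number of edges. We identify a cover of $X$
with its fibre over a base point, a right $\Ga$-set. It is \emph{even} if
$\Ga$ acts by even permutations.

Fix $1\neq\alpha\in N_0$, an axis of $\alpha$, and a hyperplane $\ww$
crossed by this axis. The stabilizer $W$ of $\ww$ in $\Ga$ is quasiconvex.
It has infinite index, because the hyperplanes $\alpha^i\ww$ are distinct.
In Lemma~\ref{lem.N} we shall fix a normal subgroup $N\leq N_0$ of finite
index in $\Ga$. Let $\Sigma$ be the image of $\ww$ in $X_N$, with a chosen
positive side.

\begin{defin}
A \emph{handle} in a cover $Y\to X$ is an embedding $\Sigma\to Y$ which
lifts the map $\Sigma\to X$. An \emph{$m$-piece} is a connected finite
cover with $m$ disjoint handles whose complement is connected.
\end{defin}

For example, the image in $X_N$ of any $\Ga$-translate of $\ww$ is a handle.

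\begin{rem}\label{rem.conn}
Consider disjoint connected two-sided hypersurfaces in a connected cover.
Suppose that each has non-zero algebraic intersection with some loop which
misses all the others. Then every edge of the dual graph is a loop, so the
complement of their union is connected.
\end{rem}

We treat alternating and classical groups together.

\begin{defin}
A \emph{space} $V$ is a finite set, a finite vector space, or a finite
vector space with a non-degenerate symplectic, unitary or quadratic form.
We write $I(V)$ for its automorphism group and $G(V)$ for the derived
subgroup of $I(V)$.
\end{defin}

Quadratic forms are required to have non-degenerate polar form. The sign
$\oplus$ means disjoint union, direct sum or orthogonal sum, and the
dimension of a set is its cardinality. If $V=A\oplus B$, we regard $I(A)$
as the subgroup of $I(V)$ acting trivially on $B$. For $\dim A$ large,
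$G(A)$ is quasisimple and
\begin{equation}\label{eq.ab}
I(A)/G(A)\longrightarrow I(V)/G(V)\quad\text{is an isomorphism.}
\end{equation}
Every finite simple group of large rank $r$ is the central quotient of some
$G(V)$ with $\dim V\geq r$.

Let $Y$ be a finite cover, not necessarily connected, with disjoint handles.
Over each component place a trivial bundle whose fibre is a space. Let
$V_\Sigma$ be the sum of these fibres, with one summand for each handle,
and let $\theta\in I(V_\Sigma)$. Cut along the handles, push forward to
$X$, and glue the negative sides to the positive sides by $\theta$. The
result is a flat bundle. Indeed, where several sheets of $\Sigma$ meet in
$X$, the corresponding gluing maps act on different summands and hence
commute. We obtain the \emph{reglued representation}
\[
\Ga\to I(V),\qquad V=\bigoplus_{y\in Y}V_y .
\]
If the fibres are single points, then $\theta$ is a permutation of the
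handles and the result is again a cover.

Regluing multiplies the monodromy of a loop by conjugates of
$\theta^{\pm1}$. Moreover, an even permutation of isomorphic summands is a
product of commutators. This gives the following.

\begin{lem}\label{lem.even}
If the original representation lies in $G(V)$, and $\theta\in G(V_\Sigma)$,
then the reglued representation lies in $G(V)$. The first condition holds
if $Y$ is a union of even covers, each with a constant fibre.
\end{lem}

\section{Cofinal Expanders from Finite Simple Groups}\label{sect.proofs}

\subsection{Covers with Handles}

Here we construct two kinds of covers: chains, which detect a given element
of $\Ga$, and pieces of every large degree.

\subsubsection{Theoretical Background I -- Special Hyperbolic Groups}

In $\Ga$, double cosets of quasiconvex subgroups are closed in the
profinite topology \cite{HW,Mi06}. We use this in the following form.

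\begin{lem}\label{lem.sep}
Let quasiconvex subgroups $K_A,K_B$ act cocompactly on subcomplexes $A,B$
of $\CC$, and let $D\geq0$. Then $\Ga$ has a normal subgroup of finite
index in which every element $g$ with $d(A,gB)\leq D$ belongs to $K_AK_B$.
\end{lem}

\begin{proof}
The elements $g\in\Ga$ with $d(A,gB)\leq D$ form finitely many double
cosets $K_AgK_B$. Those not containing $1$ form a closed set.
\end{proof}

The next result is the case of two subgroups in a theorem of Shepherd.

\begin{theo}\cite[Theorem 1.6]{Sh}.\label{thm.Sh}
Let $P_1,P_2$ be quasiconvex subgroups of a virtually compact special
hyperbolic group $\Lambda$, all of whose conjugates $P_1^g$, $P_2^h$ have
finite intersection. Then there are a normal subgroup $\dot\Lambda$ of
finite index and a homomorphism $\dot\Lambda\to P_1$ which is the identity
on $P_1\cap\dot\Lambda$ and trivial on every $P_2^h\cap\dot\Lambda$.
\end{theo}

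\begin{cor}\label{cor.Sh}
Let $N_1\leq N_0$ have finite index, let $K_1,\dots,K_m\leq N_1$ be
quasiconvex, and let $1\ne f\in N_1$ have no non-trivial power conjugate in
$N_1$ into any $K_j$. Then some finite index subgroup $N_2\leq N_1$ has a
homomorphism to $\ZZ$ which is non-zero on $N_2\cap\langle f\rangle$ and
vanishes on $N_2\cap K_j^g$ for all $j$ and all $g\in N_1$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm.Sh} to $\Lambda=N_1*F(t_1,\dots,t_m)$,
$P_1=\langle f\rangle$ and $P_2=K_1^{t_1}*\dots*K_m^{t_m}$, and restrict to
$N_1$. By normal forms, $P_2$ is undistorted and meets the conjugates of
$P_1$ trivially.
\end{proof}

For $f\in\Ga$ of infinite order, $E(f)$ denotes the maximal elementary
subgroup containing $f$. It consists of the elements which conjugate some
non-trivial power of $f$ to a power of $f$.

\begin{theo}\label{thm.hyp}
\begin{enumerate}
\item[(i)] \cite[Proposition 1]{Mi05}. For every quasiconvex subgroup of
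infinite index in $\Ga$, some element of infinite order has no non-trivial
power conjugate into it.
\item[(ii)] \cite[Lemma 3.8]{Ol}. Let $H\leq\Ga$ be non-elementary, and
assume that the groups $E(h)$, for $h\in H$ of infinite order, have trivial
intersection. Then $H$ contains infinitely many elements $f$ of infinite
order with $E(f)=\langle f\rangle$, no two of which have conjugate
non-trivial powers.
\end{enumerate}
\end{theo}

\subsubsection{The Choice of $N$}

Closures below are taken in $\CC\cup\partial\Ga$.

\begin{lem}\label{lem.geom}
There are constants $1\leq R\leq R'$ with the following properties.
\begin{enumerate}
\item[(i)] If two hyperplanes are at distance at least $R$, and
$\mathsf H,\mathsf H'$ are the disjoint half-spaces which they bound, then
some point of $\partial\Ga$ lies outside the closure of
$\mathsf H\cup\mathsf H'$.
\item[(ii)] If a geodesic crosses a hyperplane $\hh$ and then reaches a
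vertex at distance $R'$ from $\hh$, then on the way it crosses a hyperplane
at distance at least $R$ from $\hh$.
\item[(iii)] If an axis crosses $\hh$, then its distance from $\hh$ tends
to infinity in both directions. So each of its ends lies outside the
closure of the opposite half-space.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $\Ga$ is non-elementary and acts cocompactly, from every vertex
$p$ one sees three boundary points with bounded mutual Gromov products.
Take $p$ midway between the hyperplanes. Any two vertices of $\mathsf H$
are reached from $p$ by geodesics through the gate of $p$ in $\mathsf H$,
so their Gromov product is at least $d(p,\mathsf H)\geq\lfloor R/2\rfloor$.
For large $R$, the closure of $\mathsf H$ therefore contains at most one of
the three points. The same holds for $\mathsf H'$.

(ii) Let triangles be $\delta$-slim, with $\delta$ an integer. Let $x$ be
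the vertex and $z$ its gate in the carrier of $\hh$. The hyperplanes
crossing $[z,x]$ separate $x$ from this carrier, so our geodesic crosses
them all. Take $y\in[z,x]$ with $d(z,y)=R+2\delta+1$. Suppose that a
hyperplane $\hh'$ crosses $[y,x]$ and $d(\hh,\hh')<R$. Form a quadrilateral
from a part of $[z,x]$, a shortest path between the two carriers, and one
geodesic in each carrier. It is $2\delta$-slim, so $d(y,\hh')\leq2\delta$.
Only boundedly many hyperplanes satisfy this inequality, and it suffices to
take $R'$ large.

(iii) Let the axis belong to $\ga$. The hyperplanes $\ga^i\hh$ are
distinct, as they cross a geodesic in distinct edges. Hence only finitely
many of them meet a given ball. The last assertion follows from the
convexity of half-spaces.
\end{proof}

Call a pair of hyperplanes \emph{admissible} if they are crossed by a
common axis and their distance lies in $[R,R']$. There are finitely many
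$\Ga$-orbits of such pairs.

\begin{lem}\label{lem.N1}
There is a finite index normal subgroup $N_1\leq N_0$ of $\Ga$ such that
every finite index normal subgroup $N\leq N_1$ satisfies the following.
\begin{enumerate}
\item[(i)] Distinct $N$-translates of a hyperplane are at distance greater
than $R'$.
\item[(ii)] The axis of $\alpha$ crosses in the same direction all the
$N$-translates of $\ww$ which it meets.
\item[(iii)] Let $(\hh,\hh')$ be admissible. All $N$-translates of $\hh'$
are at distance at least $R$ from $\hh$, and the images of $\hh$ and $\hh'$
in $X_N$ have connected complement. Moreover, some $\Ga$-translate of $\ww$
has all its $N$-translates at distance greater than $R'$ from
$\hh\cup\hh'$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem.sep} finitely many times. For an axis we use the
cyclic group translating it. For a hyperplane we use its stabilizer in
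$N_0$, which preserves its sides. This gives (i) and the first assertion of
(iii). It also gives (ii), since the translates in question are then of the
form $\alpha^i\ww$, with the translated positive side.

Let $\mathsf H,\mathsf H'$ be the disjoint half-spaces of an admissible
pair. By Lemma~\ref{lem.geom} there are non-empty open sets
$O,O_{\mathsf H}\subset\partial\Ga$, the first missing the closure of
$\mathsf H\cup\mathsf H'$ and the second missing the closure of
$\CC\setminus\mathsf H$. Pairs of fixed points of elements of $N_0$ are
dense in $\partial\Ga\times\partial\Ga$. Hence some axis runs from
$O_{\mathsf H}$ to $O$. It crosses $\hh$ but not $\hh'$. By
Lemma~\ref{lem.sep} we may assume that it crosses no $N$-translate of
$\hh'$, and crosses those of $\hh$ in one direction only. The same applies
with $\hh$ and $\hh'$ interchanged, so Remark~\ref{rem.conn} gives the
connectedness.

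Finally, choose $g$ with attracting point in $O$ and repelling point
outside the closure of $\ww$. For large $i$ the hyperplane $g^i\ww$ is at
distance greater than $R'$ from $\hh\cup\hh'$. Lemma~\ref{lem.sep} extends
this to its $N$-translates.
\end{proof}

\begin{lem}\label{lem.N}
There are a finite index normal subgroup $N\leq N_1$ of $\Ga$ and an
epimorphism from $N$ onto a free abelian group $\mathbb A\neq0$ with the
following properties. Its kernel is normal in $\Ga$ and contains $N\cap W$
and $N\cap\langle\alpha\rangle$, and $\Ga/N$ acts faithfully on
$\mathbb A$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm.hyp}(i), some $1\neq x\in N_1$ has no non-trivial power
conjugate into $W$. The normal core of $E(x)$ is finite, hence trivial. So
there are conjugates $x_1,\dots,x_m$ of $x$ for which the groups $E(x_i)$
are distinct and have trivial intersection. For large $n$ the group
$H=\langle x_1^n,\dots,x_m^n\rangle$ is free, and reduced words in these
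generators trace quasigeodesics with constants independent of $n$.

Suppose that a non-trivial element of $H$ is conjugate into $W$. Then a
path labelled $x_i^{n}$ lies near a coset of $W$, at a distance independent
of $n$. For large $n$ the pigeonhole principle conjugates a non-trivial
power of $x_i$ into $W$, which is impossible. Hence
Theorem~\ref{thm.hyp}(ii) gives $1\ne f\in N_1$ with $E(f)=\langle f\rangle$
and with no non-trivial power conjugate into $W$ or $\langle\alpha\rangle$.

Let $g$ run over coset representatives of $N_1$ in $\Ga$. Apply
Corollary~\ref{cor.Sh} to the subgroups $N_1\cap W^g$ and
$N_1\cap\langle\alpha\rangle^g$, together with $\langle f\rangle^g$ for
$g\notin N_1$. The last ones are allowed because $E(f)\leq N_1$. We get
$\nu\colon N_2\to\ZZ$, and we may take $N_2$ normal in $\Ga$.

Let $\mathcal M\subset\Hom(N_2,\QQ)$ be spanned by the $\Ga$-orbit of
$\nu$, and let $N$ be the kernel of the action of $\Ga$ on $\mathcal M$.
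Evaluation on a power of $f$ shows that no $g\notin N_1$ fixes $\nu$. Thus
$N_2\leq N\leq N_1$. The elements of $\mathcal M$ are $N$-invariant, so
they extend uniquely to homomorphisms $N\to\QQ$. These vanish on $N\cap W$
and $N\cap\langle\alpha\rangle$. Let $\mathbb A$ be the image of $N$ in the
dual of $\mathcal M$.
\end{proof}

This fixes $N$, and with it the meaning of the word handle.

\subsubsection{Chains and Pieces}

\begin{prop}\label{prop.chain}
For every $1\neq\ga\in N$ there is a cover $Y_\ga$ of degree $O(|\ga|)$,
with $O(|\ga|)$ disjoint handles, such that
\begin{enumerate}
\item[(i)] some loop freely homotopic to $\ga$ has a lift which is not
closed and misses the handles;
\item[(ii)] every point of $Y_\ga$ is joined to a handle by a path whose
length is bounded independently of $\ga$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be an axis of $\ga$ and $\hh_0$ a hyperplane which it crosses. Let
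$\hh_{i+1}$ be the first hyperplane crossed by $L$ after $\hh_i$ with
$d(\hh_i,\hh_{i+1})\geq R$. By Lemma~\ref{lem.geom} it exists, and the open
segment $L_i$ of $L$ between $\hh_i$ and $\hh_{i+1}$ stays within $R'$ of
$\hh_i$. So $(\hh_i,\hh_{i+1})$ is admissible.

Let $h_i$ be the image of $\hh_i$ in $X_N$, and let $w_i$ be the handle
given for this pair by Lemma~\ref{lem.N1}(iii). Then $h_i,h_{i+1},w_i$ are
disjoint, and the image of $L_i$ misses $w_i$. It misses $h_i$ by
Lemma~\ref{lem.N1}(i). It also misses $h_{i+1}$, because all $N$-translates
of $\hh_{i+1}$ are at distance at least $R$ from $\hh_i$, and $L_i$ crosses
no such hyperplane.

Take a fundamental segment for $\ga$ on $L$ whose first edge crosses
$\hh_1$. It ends in some $L_m$ with $1\leq m=O(|\ga|)$. Take copies
$X^{(0)},\dots,X^{(m)}$ of $X_N$. For $1\leq i\leq m$, cut $X^{(i-1)}$ and
$X^{(i)}$ along $h_i$ and glue them crosswise. The result is $Y_\ga$, and
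its handles are the $w_i\subset X^{(i)}$.

The lift of our segment which starts in $X^{(0)}$ follows $L_i$ in
$X^{(i)}$ and ends in $X^{(m)}$. This proves (i). Since
$X_N\setminus(h_i\cup h_{i+1})$ is connected, every point of $X^{(i)}$ is
joined to $w_i$ inside $X^{(i)}$. Only finitely many triples
$(h_i,h_{i+1},w_i)$ exist in $X_N$, and (ii) follows.
\end{proof}

\begin{prop}\label{prop.piece}
For every $m$, there are even $m$-pieces of all sufficiently large degrees.
\end{prop}

\begin{proof}
We first find, for each prime $p$, an $(m+2)$-piece $Y_p$ of degree prime
to $p$. Let $p'$ be a much larger prime, so that $\Ga/N$ acts faithfully on
$A=\mathbb A/p'\mathbb A$. Put $N'=\ker(N\to A)$ and $Q=\Ga/N'$. By
Lemma~\ref{lem.N}, both $\Sigma$ and the closed curve in $X_N$ given by the
axis of $\alpha$ lift to $X_{N'}$ with degree one. Let $\Omega\subset
X_{N'}$ be the union of the images of $\ww$ and of this axis. It is the
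image of a compact set independent of $p'$. Hence
$B=\{g\in Q: g\Omega\cap\Omega\neq\emptyset\}$ has bounded size.

A Sylow $p$-subgroup $P$ of $Q$ embeds in $\Ga/N$, so $|C_A(u)|\leq|A|/p'$
for $1\neq u\in P$. Therefore at most $|P||B||A|/p'$ elements $a\in A$
satisfy $a^{-1}ua\in B$ for some such $u$. For large $p'$ we can choose
$a_1,\dots,a_{m+2}$ among the other elements, one at a time, so that
$a_i\notin Pa_jB$ for $j<i$. Then the sets $ua_i\Omega$, with $u\in P$, are
pairwise disjoint. Thus the $a_i\Omega$ embed disjointly in
$Y_p=P\backslash X_{N'}$. This is an $(m+2)$-piece by
Lemma~\ref{lem.N1}(ii) and Remark~\ref{rem.conn}.

For odd $p$, the cover $Y_p\sqcup Y_p$ is even and has degree prime to $p$.
If $Y_2$ has a non-trivial sign character $\chi$, let $Y_2'$ be its fibre
product with $X_{\ker\chi}$. As $\deg Y_2$ is odd, $Y_2'$ is connected and
has sign character $\chi$. It is an $(m+2)$-piece, since $N\leq\ker\chi$
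and so the handles and their dual curves lift. Thus either $Y_2$ or
$Y_2\sqcup Y_2'$ is an even cover of odd degree.

The degrees of these even covers have no common factor. Hence every large
integer is the degree of an even cover with at least two components, each
an $(m+2)$-piece. Reglue the first handles of the components by a full
cycle. If this cycle is odd, also transpose the second handles of two
components. The result is connected, and it is even by
Lemma~\ref{lem.even}. Any $m$ unused handles of one component make it an
$m$-piece.
\end{proof}

\subsection{A Word Acting as a Three-Cycle}

Let $Z$ be a piece with two distinguished handles $\mathsf t,\mathsf b$,
and let $H\leq\Ga$ be the stabilizer of a point $z_0\in Z$. Reading the
crossings of a loop with these handles gives an epimorphism
$\varphi\colon H\to F$ onto the free group $F=\langle t,b\rangle$. An
$F$-set $\Phi$ then defines a cover $Z[\Phi]$ of $Z$. It consists of copies
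of $Z$ indexed by $\Phi$, reglued along $\mathsf t$ and $\mathsf b$ by the
permutations $t$ and $b$. We use three $F$-sets.
\begin{itemize}
\item $\Phi_0=\ZZ$, where $t$ is the shift and $b$ is trivial.
\item $\Phi_\beta=\ZZ$, where $t$ is the shift and $b$ is a finitely
supported permutation $\beta$.
\item $\Phi_1=\ZZ^2$, where $t$ shifts the first coordinate, and $b$ sends
$(0,j)$ to $(0,j+1)$ and fixes all other points.
\end{itemize}
For a $1$-piece $Y$, we let $Z[\Phi_0]\#Y$ be the cover obtained by
transposing the handle of $Y$ with the handle $\mathsf b$ of copy $0$.

\begin{prop}\label{prop.cycle}
There are even pieces $Z$ and $Y$ of distinct odd prime degrees $d$ and
$e$, a permutation $\beta$ and an element $c\in\Ga$ such that
\begin{enumerate}
\item[(i)] $c$ acts trivially on $Z[\Phi_0]$, $Z[\Phi_1]$ and
$Z[\Phi_0]\#Y$;
\item[(ii)] $c$ acts on $Z[\Phi_\beta]$ as a $3$-cycle of points
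$(z_0,i_1),(z_0,i_2),(z_0,i_3)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $Z$ and $Y$ from Proposition~\ref{prop.piece}, where $Z$ has
$b_1(\Ga_2)+3$ handles. Let $\Delta$ be the normal core of $H$.

We first choose $\mathsf t$ and $\mathsf b$. The intersection numbers with
the handles are linearly independent elements $\nu_i\in\Hom(\Delta,\QQ)$.
The $\Ga_2$-invariant elements form a space of dimension at most
$b_1(\Ga_2)$. So we may assume that the line $\QQ\nu_1$ is not
$\Ga$-invariant. Let $\varphi_{1j}\colon H\to F$ be defined by the handles
$1$ and $j$. Then $\ker\varphi_{12}\cdot\ker\varphi_{13}$ is the kernel in
$H$ of the intersection number with the first handle. Hence $\QQ\nu_1$ is
exactly the set of elements vanishing on both $\Delta\cap\ker\varphi_{12}$
and $\Delta\cap\ker\varphi_{13}$, and one of these subgroups is not normal
in $\Ga$. Choose $\mathsf t,\mathsf b$ accordingly and put
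$K=\Delta\cap\ker\varphi$.

As $d$ is prime, $H$ is maximal, so it is the normalizer of $K$. The
quotient $\Delta/K$ is a finitely generated free group, hence Hopfian. Thus
$K^g\not\leq K$ for $g\notin H$, and $\varphi(K^g)$ is a non-trivial normal
subgroup of $\varphi(\Delta)$. In a non-abelian free group, the commutator
of two non-trivial normal subgroups is non-trivial. Therefore
\[
J=\bigcap_{g\notin H}K^g
\]
satisfies $\varphi(J)\neq1$. On any $Z[\Phi]$, the group $J$ acts through
$\varphi$ on the points over $z_0$, and trivially on all other points.

Let $J_0\leq J$ consist of the elements satisfying (i). It is normal in
$H$. The group $F$ acts on $\Phi_0$ and $\Phi_1$ through metabelian groups,
so $J''$ is trivial on $Z[\Phi_0]$ and $Z[\Phi_1]$. An element of $J''$ then
moves only finitely many points of $Z[\Phi_0]\#Y$, and so has a positive
power in $J_0$. It follows that $\varphi(J_0)$ is a non-trivial normal
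subgroup of $F$.

Take a non-trivial reduced word
$u=t^{n_0}b^{e_1}t^{n_1}\cdots b^{e_m}t^{n_m}$ in $\varphi(J_0)$. Its
exponent sum in $t$ is zero, so $m\geq1$. We define $\beta$ as a product of
$m$ disjoint cycles while following the point $0$ along $u$. On reaching
$b^{e_i}$, we introduce a cycle through the current point and $|e_i|$ new
points, very far from each other and from all earlier points. Then $u$
moves $0$, and so acts on $\Phi_\beta$ as a non-trivial finitely supported
permutation. Conjugate $u$ by the power of $t$ which takes the least point
of its support to the greatest. The two supports share exactly one point,
so the commutator is a $3$-cycle. Let $c\in J_0$ be a preimage of this
commutator.
\end{proof}

\subsection{Epimorphisms onto Alternating and Classical Groups}
\label{sect.epi}

\subsubsection{Theoretical Background II -- Expansion and Bounded
Generation}

We use three facts about a space $U$ of large dimension $m$.
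\begin{itemize}
\item The simple quotient of $G(U)$ has $k$ generators with Kazhdan
constant at least $\kappa_0$, where $k$ and $\kappa_0>0$ are absolute
constants \cite{Ka,KLN}.
\item Every element of this simple group is a commutator \cite{LOST}.
\item The least degree $\mu(U)$ of a non-trivial irreducible complex
representation of $G(U)$ is $m-1$ if $U$ is a set, and at least $q^{m/3}$
if $U$ is a vector space over $\mathbb F_q$ \cite{LaS}.
\end{itemize}

\begin{lem}\label{lem.error}
Let $\sigma_1,\dots,\sigma_k\in G(U)$ lift the above generators. Let $K$ be
a finite group with $2|K|\leq\mu(U)$, and let $\eta_1,\dots,\eta_k\in K$ be
arbitrary. For every vector $v$ in a unitary representation of
$G(U)\times K$ and every $g\in G(U)$,
\[
\|gv-v\|\leq 8\sqrt k\,\kappa_0^{-2}\max_j\|(\sigma_j,\eta_j)v-v\| .
\]
\end{lem}

\begin{proof}
Consider an irreducible representation $\pi\otimes\psi$ with $\pi\neq1$.
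View a unit vector in it as an operator $A\colon\psi^*\to\pi$ of
Hilbert--Schmidt norm one. Then $B=(AA^*)^{1/2}$ has norm one and rank at
most $\frac12\dim\pi$. So its projection to the scalars has norm at most
$1/\sqrt2$. The conjugation action on $\mathrm{End}(\pi)$ factors through
the simple quotient and fixes only the scalars. Hence some $\sigma_j$ moves
$B$ to an operator $B'$ with $\|B-B'\|_2\geq\kappa_0/\sqrt2$.

Put $A'=(\sigma_j,\eta_j)A$, so that $B'=(A'A'^*)^{1/2}$. The
Powers--St{\o}rmer inequality \cite{PS} gives
\[
\kappa_0^2/2\leq\|B-B'\|_2^2\leq\|AA^*-A'A'^*\|_1\leq2\|A-A'\|_2 .
\]
Therefore $\sum_j\|(\sigma_j,\eta_j)v-v\|^2\geq(\kappa_0^2/4)^2\|v\|^2$ in
every representation without non-zero $G(U)$-invariant vectors. Apply this
to the component of $v$ orthogonal to the invariant vectors.
\end{proof}

The next Lemma is of the same kind as the product decompositions used in
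\cite{KLN} and \cite[Lemma 4.1]{Re}.

\begin{lem}\label{lem.overlap}
Let $\delta>0$, and let $V=A\oplus B\oplus C$ with
$\dim B\geq\delta\dim V$ and $\dim B$ large. Every element of $G(V)$ is a
product of $O(1/\delta)$ elements of $G(A\oplus B)\cup G(B\oplus C)$.
\end{lem}

\begin{proof}
Put $h=\lfloor\dim B/20\rfloor$. Call $g\in I(V)$ \emph{small} if $g-1$ has
rank at most $4h$ or, for sets, if $g$ moves at most $4h$ points. Write $V$
as a sum of $O(1/\delta)$ spaces $D_i$ of dimension at most $h$. If $g$
fixes $D_1,\dots,D_{i-1}$ pointwise, then some small element also fixes
them and agrees with $g$ on $D_i$. This is clear when there is no form.
When there is one, apply Witt's Theorem in a non-degenerate subspace of
dimension at most $4h$ which contains $D_i+D_ig$ and is orthogonal to the
earlier summands. So every element is a product of $O(1/\delta)$ small
ones.

A small element $g$ is conjugate under $I(B\oplus C)$ into $I(A\oplus B)$.
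For sets this is clear. Otherwise write $B\oplus C=D\oplus D'$, where
$\dim D\leq8h$, the space $D$ contains the projection of the image of
$g-1$, and $g$ fixes $D'$ pointwise. As $\dim B\geq2\dim D+2$, some element
of $I(B\oplus C)$ carries $D$ into $B$ and $D'$ onto a subspace containing
$C$. It conjugates $g$ as required.

Thus every element of $G(V)$ is a product of $O(1/\delta)$ elements of
$I(A\oplus B)$ and $I(B\oplus C)$. By \eqref{eq.ab}, each factor lies in the
corresponding derived group up to an element of $I(B)$. The group $I(B)$
normalizes both derived groups, so these elements can be collected at the
end. Their product lies in $I(B)\cap G(V)=G(B)$.
\end{proof}

\subsubsection{Expanding Epimorphisms of Large Girth}

Let $G$ be the simple quotient of $G(V)$, and let its rank $r$ be large.

\begin{alg}\label{alg}
{\em Constructing a homomorphism $\rho\colon\Ga\to G(V)$.}

{\bf Step 1:} Choosing the data which do not depend on $G$.

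Take $Z,Y,\beta,c$ from Proposition~\ref{prop.cycle}. Choose $\la$ so that
$c$ and the elements of $S$ are represented by loops of length at most
$\la$, and so that $[-\la,\la]$ contains $i_1,i_2,i_3$ and the support of
$\beta$. Put $q_j=4\la j$ for $1\leq j\leq2k+2$.

Let $\hat t\in H$ be given by a loop crossing $\mathsf t$ once positively
and missing $\mathsf b$, and define $\hat b$ symmetrically. Put
\begin{gather*}
g_j=\hat t^{\,q_j-i_3}\,\hat b\,\hat t^{\,i_3-q_j}\quad(j\leq 2k),\\
\omega_j=\bigl[\,c^{-1}c^{g_{2j-1}},\ c\,(c^{-1})^{g_{2j}}\bigr]\quad(j\leq k).
\end{gather*}
Choose $\la'\geq q_{2k+2}$ so that all $\omega_j$ are represented by loops
of length at most $\la'$. Put $q_*=4\la'$, and let $\ell\geq8\la'$ be a
power of $2$.

{\bf Step 2:} Choosing the small cover.

Put $\varrho=\lfloor\eps_0\log\log r\rfloor$. Let $Y_*$ consist of two
copies of $Y_\ga$ for each $\ga\in N$ with $0<|\ga|\leq\varrho$. It is
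even. If $\eps_0>0$ is a small constant, its degree $e_*$ and its number of
handles $k_*$ are at most $\sqrt{\log r}$.

{\bf Step 3:} Decomposing $V$.

Let $U_0$ be a point, a line, or a hyperbolic plane, according as $V$ is a
set, has no form, or has a form. Put $U_3=U_0^{k_*}$. Choose spaces
$U_1,U_2$, whose dimensions differ by a bounded amount, such that
\[
V\cong U^{d\ell}\oplus U_1^{\,e}\oplus U_0^{\,e_*},
\qquad U=U_1\oplus U_2\oplus U_3 .
\]
The dimensions can be matched since $\gcd(d\ell+e,d\ell)=1$; when they have
to be even, we argue with their halves. In the quadratic case the
discriminant or Arf invariant is matched by the choice of $U_1$, which
occurs an odd number of times. Both $\dim U_1$ and $\dim U_2$ are at least
a fixed positive fraction of $\dim V$.

{\bf Step 4:} Choosing the twists.

Choose $a_1,\dots,a_{2k}\in G(U)$ so that the commutators
$\sigma_j=[a_{2j-1},a_{2j}]$ lift the expanding generators.

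{\bf Step 5:} Regluing.

Take copies of $Z$ indexed by \emph{levels} $i\in\ZZ/\ell$, each with fibre
$U$. Take $Y$ with fibre $U_1$, and $Y_*$ with fibre $U_0$. Reglue the
handles $\mathsf t$ by the shift $i\mapsto i+1$. Leave the handles
$\mathsf b$ unchanged, except at the following \emph{sites}.
\begin{itemize}
\item On the interval $[-\la,\la]$, which counts as one site, permute them
by $\beta$.
\item At level $q_j$, for $j\leq 2k+1$, glue $\mathsf b$ to itself by $a_j$.
\item At level $q_{2k+2}$, exchange the summand $U_1$ with the fibre at the
handle of $Y$.
\item At level $q_*$, exchange the $k_*$ summands of $U_3$ with the fibres
at the $k_*$ handles of $Y_*$.
\end{itemize}
By \eqref{eq.ab} we can choose $a_{2k+1}\in I(U)$ so that the total gluing
map lies in $G(V_\Sigma)$. By Lemma~\ref{lem.even} the reglued
representation $\rho$ takes values in $G(V)$.
\end{alg}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
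We show that the composite of $\rho$ with $G(V)\to G$ has the required
properties.

\medskip
{\bf The girth.}
Let $\ga\in N$ with $0<|\ga|\leq\varrho$. The lift in
Proposition~\ref{prop.chain}(i) is not affected by the regluing, so
transport along it takes one summand $U_0$ to a different one. Hence
$\rho(\ga)$ is not central. Taking powers, we see that an element of
infinite order in the kernel has length greater than $\varrho/[\Ga:N]$.

There are finitely many conjugacy classes of non-trivial torsion elements.
The normal closure of each is infinite, and so contains a non-trivial
element of $N$ of bounded length. Thus the kernel is torsion-free for large
$r$, and the bound on the girth follows.

\medskip
{\bf The action of the generators.}
Ignore $Y_*$ and the twists $a_j$. The gluing pattern of the summands $U_2$
then defines a connected cover $T_0$ of degree $d\ell$, with action
$x\mapsto x*s$. The pattern of the summands $U_1$ defines a connected cover
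$T_1$ of degree $d\ell+e$, with action $x\mapsto x\cdot s$. Its underlying
set is $T_0\sqcup Y$. Neither cover depends on $G$. Put
$M=\bigoplus_{x\in T_1}V_x$.

The copies $U_{1,x},U_{2,x}\subset V_x$ will be called \emph{large blocks}.
The copies of $U_0$, in the spaces $U_{3,x}$ and over $Y_*$, are
\emph{small blocks}. A lift of a loop of length at most $\la$ meets at most
one site. So $\rho(s)$, for $s\in S$, carries each fibre onto a sum of
blocks, and
\begin{equation}\label{eq.move}
V_x\rho(s)\supset U_{1,x\cdot s}\quad(x\in T_1),\qquad
V_x\rho(s)\supset U_{2,x*s}\quad(x\in T_0).
\end{equation}

\medskip
{\bf The action of the words $\omega_j$.}
Let $\rho_0\colon\Ga\to I(M)$ be the representation obtained without
attaching $Y_*$. Write $x_m=(z_0,i_m)\in T_0$ for $m=1,2,3$.

Each lift of $c$ meets at most one site, so it can be computed in one of
the covers of Proposition~\ref{prop.cycle}. If it meets no site, it is
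closed by comparison with $Z[\Phi_0]$. At a site $q_j$ with $j\leq2k+1$,
comparison with $Z[\Phi_1]$ shows that it is closed and that $a_j$ occurs
with total exponent zero. At $q_{2k+2}$ we compare with $Z[\Phi_0]\#Y$ for
the summand $U_1$, and with $Z[\Phi_0]$ for the others. At the remaining
site we use $Z[\Phi_\beta]$. Thus $\rho_0(c)$ permutes
$V_{x_1},V_{x_2},V_{x_3}$ cyclically, by the identity map of $U$, and is
trivial on all other fibres.

The element $\rho_0(g_j)$ acts as $a_j$ on $V_{x_3}$ and trivially on
$V_{x_1}$ and $V_{x_2}$. It preserves the sum of the other fibres. Hence
$c^{-1}c^{g_j}$ acts on these three fibres as $(a_j^{-1},1,a_j)$, and
$c(c^{-1})^{g_j}$ acts as $(1,a_j^{-1},a_j)$. Both are trivial elsewhere.
It follows that $\rho_0(\omega_j)$ is $\sigma_j$ on $V_{x_3}$ and is trivial
on the other fibres.

Now attach $Y_*$. Let $D$ be the sum of the small blocks lying over $Y_*$
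or at levels within $\la'$ of $q_*$. All other sites are at least $3\la'$
levels away from $q_*$. So $\rho(\omega_j)$ agrees with $\rho_0(\omega_j)$
on every block outside $D$, and it permutes the blocks of $D$. Therefore
\begin{equation}\label{eq.error}
\rho(\omega_j)=(\sigma_j,\eta_j)\in G(V_{x_3})\times K,
\qquad K=I(D)\cap G(V).
\end{equation}
We have $\dim D=O(\sqrt{\log r})$. Thus $|K|\leq r^{o(1)}$ for sets, and
$|K|\leq q^{O(\log r)}$ otherwise. In both cases $2|K|\leq\mu(U)$ for large
$r$.

\medskip
{\bf Expansion on $M$.}
Call a sum of blocks $A$ \emph{controlled} if
\[
\|gv-v\|\leq C\max_{s\in S}\|\rho(s)v-v\|
\]
for all $g\in G(A)$ and all vectors $v$ in unitary representations of
$G(V)$, with $C$ bounded. We shall apply the following rules a bounded
number of times.
\begin{enumerate}
\item[(a)] A subsum of a controlled sum is controlled.
\item[(b)] If a sum of fibres $A$ is controlled and $s\in S$, then
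$A\rho(s)$ is controlled.
\item[(c)] If two controlled sums share a large block, then their sum is
controlled.
\end{enumerate}
Rule (a) is obvious, (b) follows by conjugation, and (c) is
Lemma~\ref{lem.overlap}.

The words $\omega_j$ do not depend on $G$. So $V_{x_3}$ is controlled, by
\eqref{eq.error} and Lemma~\ref{lem.error}. Any $x\in T_0$ is joined to
$x_3$ by a fixed path missing all the handles $\mathsf b$. The
corresponding element of $\Ga$ conjugates $G(V_{x_3})$ to $G(V_x)$, so
$V_x$ is controlled. By \eqref{eq.move} and the connectedness of $T_1$, the
same holds for all $x\in T_1$.

Let $\sim$ be the smallest equivalence relation on $T_1$ which is invariant
under the action $x\mapsto x\cdot s$ and satisfies $x\cdot s\sim x*s$ for
$x\in T_0$ and $s\in S$. It is generated in a bounded number of steps.
Induction on these steps, using \eqref{eq.move} and rules (a)--(c), shows
that $V_x+V_{x'}$ is controlled whenever $x\sim x'$.

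The transitive $\Ga$-set $T_1/\!\sim$ is a quotient of both $T_0$ and
$T_1$. Its size therefore divides $\gcd(d\ell,d\ell+e)=1$. So all points
are equivalent, and $M$ is controlled by rule (c).

\medskip
{\bf Expansion on $V$.}
Put $M_0=M$ and $M_{i+1}=M_i+\sum_{s\in S}M_i\rho(s)$. Each $M_i$ is the
sum of $M$ and some fibres over $Y_*$. By rules (b) and (c), $M_i$ is
controlled as long as $i$ is bounded.

By Proposition~\ref{prop.chain}(ii), from any $y\in Y_*$ a path of bounded
length leads through a handle into the copy of $Z$ at level $q_*$. So a
word of bounded length carries $V_y$ into $M$. Following this word until it
first enters $M$, we find that $V_y\subset M_i$, with $i$ bounded
independently of $y$ and $\varrho$. Hence $V$ is controlled.

Apply this to the vector fixed by $\rho(\Ga)$ given by the trivial coset in
$\ell^2(G(V)/\rho(\Ga))$. It shows that $\rho$ is surjective. In a
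representation without non-zero invariant vectors, averaging over $G(V)$
gives $\|v\|\leq\max_g\|gv-v\|$. Thus $\kappa(\rho)\geq1/C$, and the same
bound holds for the quotient $G$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor.geom} and~\ref{cor.cubic}]
The orbifold group of $O$ is hyperbolic and has no non-trivial finite
normal subgroup. It acts properly and cocompactly on a CAT(0) cube complex
\cite{BW}. The kernels given by Theorem~\ref{thm.main} are normal and
torsion-free, so they define regular manifold covers. Their injectivity
radius grows at least linearly with the girth. The bound on $\la_1$ follows
from the usual comparison with the Cayley graph \cite{Br}. For
Corollary~\ref{cor.cubic}, take $\Ga=C_2*C_2*C_2$.
\end{proof}

\subsubsection{A Conjecture on the Girth}\label{sect.conj}

Our argument loses one logarithm in each of two places. Step 2 of
Algorithm~\ref{alg} uses a separate chain for every short element, so the
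degree of $Y_*$ is exponential in the girth. Then, for alternating groups,
Lemma~\ref{lem.error} requires this degree to be less than logarithmic in
$r$.

The second loss does not occur for classical groups. There the condition
$2|K|\leq\mu(U)$ still holds when $e_*,k_*\leq r^{1/3}$, and the same proof
gives girth at least $\eps\log r$. Conjecture~\ref{conj.girth} would follow
from a cover of polynomial degree which has the properties of
Proposition~\ref{prop.chain} for all short elements at once, together with
a choice of generators of $A_m$ for which Lemma~\ref{lem.error} tolerates
given errors on $m^{\eps}$ points.

\end{document}
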